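\documentclass{amsart}
\usepackage{amssymb,enumerate,url}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\PGL}{PGL}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{On the number of normal polynomials of bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n$ be a prime $\ge 5$, or any sufficiently large integer.
We show that the number of monic irreducible integer polynomials of degree $n$
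and height at most $H$ whose root field is Galois over $\Q$ is asymptotic to
$c_n H(\log H)^{n-1}$, with an explicit $c_n>0$. We also obtain an asymptotic
formula for each Galois group separately. For example, for cyclic groups of
prime order $\ge 5$ this replaces Bhargava's bound $O(H^2)$ by the true
rate of growth.
\end{abstract}

\maketitle

\section{Introduction}

Let $f \in \Z[x]$ be monic of degree $n$. Its \textbf{height} is the largest
absolute value of its coefficients. Bhargava \cite{Bhargava}, confirming a
conjecture of van der Waerden \cite{vdW}, proved that only $O(H^{n-1})$ such
polynomials of height at most $H$ have Galois group different from $S_n$.
The finer problem of counting the polynomials with a prescribed transitive
group has been much studied, but the order of growth is known for very few
groups. For degrees $3$ and $4$ see Chow and Dietmann \cite{CD} and
Xiao \cite{Xiao}.

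The smallest transitive groups are the regular ones. We call $f$
\textbf{normal} if it is irreducible and $\Q[x]/(f)$ is Galois over $\Q$.
For a group $G$ of order $n$, write $E(G,H)$ for the number of monic normal
polynomials of height at most $H$ with Galois group isomorphic to $G$.
Lemke Oliver and Thorne \cite{LOT} bounded $E(G,H)$ by counting first the
fields that can occur and then the polynomials that define each field. They
obtained $O(H^{3n/4+1/4+\varepsilon})$ for $n \ge 5$, and
$O(H^{3-2/\ell}(\log H)^{\ell-1})$ for the cyclic group $C_\ell$ of odd prime
order $\ell$. Bhargava \cite{Bhargava} improved these bounds to
$O(H^{3n/11+1.164})$ and $O(H^2)$ respectively, and Lemke Oliver \cite{LO}
showed that $E(G,H) \ll H^{c\sqrt{n}}$ for an absolute constant $c$. Further
upper bounds for regular groups are given by Ben-Porath \cite{BP1}. Very
recently he has also used a uniform Bombieri--Lang theorem to bound the number
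of irreducible polynomials with group other than $S_n$ by
$O(H^{\lceil n/2\rceil+1})$ for $n \ge 6$, and the number with primitive group
other than $A_n$, $S_n$ by $O(H^7)$ \cite{BP2}. We are not aware of an
asymptotic formula for $E(G,H)$ for any group of order at least $5$.

In this paper we give such a formula for all groups of prime order $\ge 5$,
and for all but finitely many finite groups. Let $\cF(G)$ be the set of Galois
number fields $F \subset \C$ with group isomorphic to $G$. For a number field
$F$ of signature $(r_1,r_2)$ and discriminant $\Delta_F$, put
\[
r_F=r_1+r_2, \qquad \kappa_F=\frac{2^{r_1}(2\pi)^{r_2}}{\sqrt{|\Delta_F|}}.
\]
If $F \in \cF(G)$ then $r_F=n$ or $n/2$. If $\cF(G)$ is empty then of course
$E(G,H)=0$.

\begin{theorem}\label{thm:main}
Let $G$ be a group of order $n$, where $n$ is a prime $\ge 5$ or
$n \ge 10^{40}$. Suppose $\cF(G) \ne \emptyset$, and let $r$ be the largest
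value of $r_F$ for $F \in \cF(G)$. Then, as $H \to \infty$,
\[
E(G,H) \sim c(G)\, H(\log H)^{r-1}, \qquad
c(G)=\frac{1}{n\,(r-1)!}\sum_{\substack{F \in \cF(G)\\ r_F=r}} \kappa_F,
\]
and the series converges.
\end{theorem}

For $n=2$, $3$, $4$ the series diverges, so some restriction on $n$ is needed.
We have not tried to optimize the number $10^{40}$, and the composite degrees
$6 \le n<10^{40}$ are left open.

The \textbf{measure} of an algebraic integer $\theta$ is
$M(\theta)=\prod \max(1,|\theta'|)$, the product being over the conjugates
$\theta'$ of $\theta$. If $F=\Q(\theta)$ has degree $n$, then Mahler's
inequality \cite{Mahler} gives $|\Delta_F| \le n^n M(\theta)^{2n-2}$. This
allows far too many fields. Even with Malle's conjecture, it leads in
\cite{LOT} only to the bound $O(H^{5-4/n+\varepsilon})$ for normal polynomials.
Theorem~\ref{thm:main} rests on the following improvement of Mahler's
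inequality for Galois fields.

\begin{theorem}\label{thm:disc}
Let $G$ be a group of order $n$. For $X \ge 2$ let $\Theta(X)$ be the set of
algebraic integers $\theta$ with $\Q(\theta) \in \cF(G)$ and $M(\theta) \le X$.
\begin{enumerate}[(i)]
\item If $n=\ell$ is a prime $\ge 5$, then every $\theta \in \Theta(X)$
satisfies $\Delta_{\Q(\theta)} \le (2\ell^2 M(\theta))^{\ell-1}$.
\item Suppose $n>120$. Let $A \ge 1$ and $\varepsilon>0$, and put
\[
\eta=\frac{45(\log n)^2}{\sqrt{n}}+\frac{144(\log n)^3}{A}.
\]
Then all but $O_{n,\varepsilon}(X^{2/3+\eta+\varepsilon})$ of the
$\theta \in \Theta(X)$ satisfy
\begin{equation}\label{eqn:disc}
|\Delta_{\Q(\theta)}| \le (n!)^2\, M(\theta)^{12A\log n}.
\end{equation}
\end{enumerate}
\end{theorem}

Summing over the groups of order $n$ gives the total number of normal
polynomials.

\begin{corollary}\label{cor}
Let $n$ be as in Theorem~\ref{thm:main}. The number of monic normal polynomials
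of degree $n$ and height at most $H$ is asymptotic to $c_nH(\log H)^{n-1}$,
where
\[
c_n=\frac{2^n}{n!}\sum_F \Delta_F^{-1/2}>0
\]
and $F$ runs through the totally real Galois fields of degree $n$. For a prime
$\ell \ge 5$,
\[
c_\ell=\frac{2^\ell}{(\ell-1)\,\ell!}\left(
\Bigl(1+\frac{\ell-1}{\ell^{\ell-1}}\Bigr)
\prod_{p \equiv 1 \bmod \ell}\Bigl(1+\frac{\ell-1}{p^{(\ell-1)/2}}\Bigr)-1\right).
\]
\end{corollary}

\noindent\textbf{Remark.}
Take $A=(\log n)^4$ in Theorem~\ref{thm:disc}. For large $n$, Mahler's exponent
$2n-2$ drops to $12(\log n)^5$, with $O(X^{3/4})$ exceptions. Exceptions do
occur. Fix an odd prime $d$, let $p$ be a large prime, and take
$\theta=\zeta_d+p^{1/d}$. Then $\Q(\theta)$ is Galois of degree $n=d(d-1)$, we
have $M(\theta) \asymp p^{d-1}$, and the discriminant is divisible by
$p^{(d-1)^2}$. The exponent here is about $\sqrt{n}$.

\medskip

Apart from standard tools, the proof for large $n$ uses the determinant method
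in the form due to Broberg \cite{Broberg}, the linear Kneser theorem of Hou,
Leung and Xiang \cite{HLX}, Mazur's torsion theorem \cite{Mazur}, and Lemke
Oliver's bound for the number of Galois fields \cite{LO}. Each is stated where
it is needed. Implied constants depend only on the degree, unless subscripts
indicate otherwise.

\section{Integers of Bounded Measure in a Given Field}

Let $F$ be a number field of degree $n$. By a \textbf{box} we mean a set
\[
\cB=\{x \in F\otimes\R \;:\; |x_v| \le B_v \text{ for all } v \mid \infty\},
\qquad B_v \ge 1.
\]
Its \textbf{size} is $V=\prod_v B_v^{[F_v:\R]}$. Let
$\lambda_1 \le \dots \le \lambda_n$ be the successive minima of $\OO_F$ with
respect to $\cB$. As $1 \in \cB$ we have $\lambda_1 \le 1$. Minkowski's second
theorem and the usual lattice point estimate \cite{Henk} give
\begin{equation}\label{eqn:mink}
\lambda_1\cdots\lambda_n \asymp \frac{\sqrt{|\Delta_F|}}{V}, \qquad
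\#(\OO_F \cap \cB) \ll \frac{1}{\lambda_1\cdots\lambda_k},
\end{equation}
where $k$ is the number of indices $i$ with $\lambda_i \le 1$.

\begin{lemma}\label{lem:box}
We have $\#(\OO_F \cap \cB) \ll V|\Delta_F|^{-1/2}+V^{1/2}$.
\end{lemma}
\begin{proof}
A non-zero integer has norm at least $1$ in absolute value, so
$\lambda_1^nV \ge 1$. If $k \le n/2$, the count is therefore
$\ll V^{k/n} \le V^{1/2}$.

Suppose $k>n/2$. Under the trace form, the lattice dual to $\OO_F$ is the
inverse different, and the polar body of $\cB$ lies in
$\{y : |y_v| \le 1/B_v\}$. A non-zero element of the inverse different has norm
at least $1/|\Delta_F|$ in absolute value. Hence the first minimum of the dual
lattice is at least $(V/|\Delta_F|)^{1/n}$. By Mahler's transference theorem
\cite[Chapter VIII]{Cassels}, $\lambda_n \ll (|\Delta_F|/V)^{1/n}$. Now
\eqref{eqn:mink} bounds the count by a constant times
\[
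\frac{V}{\sqrt{|\Delta_F|}}\,\lambda_{k+1}\cdots\lambda_n \ll
\frac{V}{\sqrt{|\Delta_F|}}\Bigl(\frac{|\Delta_F|}{V}\Bigr)^{(n-k)/n}.
\]
The exponent $(n-k)/n$ lies in $[0,1/2]$, and the two endpoints give the two
terms in the lemma.
\end{proof}

For $\theta \in \OO_F$ let $M_F(\theta)=\prod_\tau \max(1,|\tau\theta|)$, where
$\tau$ runs over the embeddings of $F$. This equals $M(\theta)$ when $\theta$
generates $F$. Call a box \textbf{dyadic} if every $B_v$ is a power of $2$.
If $M_F(\theta) \le X$, then $\theta$ lies in a dyadic box of size at most
$2^nX$. Summing over these boxes, for $X \ge 2$,
\begin{equation}\label{eqn:dyadic}
\sum V \ll X(\log X)^{r_F-1}, \qquad \sum V^{1/2} \ll X^{1/2}(\log X)^{r_F-1}.
\end{equation}
If $r_F \ge 2$ and one side $B_v$ is prescribed, the first sum is
$\ll X(\log X)^{r_F-2}$, uniformly in the prescribed value. From
Lemma~\ref{lem:box} we obtain
\begin{equation}\label{eqn:uniform}
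\#\{\theta \in \OO_F : M_F(\theta) \le X\} \ll
\bigl(X|\Delta_F|^{-1/2}+X^{1/2}\bigr)(\log X)^{r_F-1}.
\end{equation}

Write $E_F(H)$ for the number of monic irreducible polynomials in $\Z[x]$ of
height at most $H$ having a root that generates $F$. By Landau's inequality such
a root has measure at most $\sqrt{n+1}\,H$. For the measure in place of the
height, the next lemma is a special case of results of Barroero \cite{Barroero}
and Widmer \cite{Widmer}.

\begin{lemma}\label{lem:fixed}
Let $F$ be Galois of degree $n \ge 5$, and let $r=r_F$. Then
\[
E_F(H) \sim \frac{\kappa_F}{n\,(r-1)!}\,H(\log H)^{r-1}.
\]
\end{lemma}
\begin{proof}
Put $X=\sqrt{n+1}\,H$. The number $nE_F(H)$ counts the generators
$\theta \in \OO_F$ of $F$ whose characteristic polynomial has height at most $H$.
Among the $\theta$ with $M_F(\theta) \le X$, those in a proper subfield $K$
satisfy $M_K(\theta) \le X^{1/2}$, and are negligible by \eqref{eqn:uniform}
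applied to $K$. Those with a conjugate of absolute value less than $n$ lie in
dyadic boxes with a bounded side, and number $O(X(\log X)^{r-2})$.

If all conjugates of $\theta$ have absolute value at least $n$, then the height
of its characteristic polynomial is $|\Norm\theta|=M_F(\theta)$, since
$\binom{n}{k} \le n^k$. It remains to count such $\theta$ with
$|\Norm\theta| \le H$. Let $R$ be the regulator of $F$ and $w$ the number of
roots of unity. The admissible generators of a principal ideal of norm
$m \ge n^n$ correspond, $w$ to one, to the points of a translate of the unit
lattice in a simplex of volume $(\log m-n\log n)^{r-1}/(r-1)!$. Their number is
\[
\frac{w(\log m)^{r-1}}{(r-1)!\,R}+O_F\bigl((\log m)^{r-2}\bigr).
\]
The number of principal ideals of norm at most $H$ is asymptotic to
$\kappa_FRH/w$. Partial summation finishes the proof.
\end{proof}

\section{Ramified Primes and Multilinear Traces}\label{sec:prime}

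Throughout this section $F$ is cyclic of prime degree $\ell \ge 5$, and $\sigma$
generates its Galois group. The field is totally real. Let $q_F$ be the product
of the ramified primes. The conductor of $F$ is $q_F$ or $\ell q_F$, so
\begin{equation}\label{eqn:cond}
q_F^{\ell-1} \le \Delta_F \le (\ell q_F)^{\ell-1}.
\end{equation}
Modulo a ramified prime of $F$, all conjugates of an integer coincide, and this
can be used to produce non-zero rational integers divisible by $q_F$. The device
is applied by Gras \cite{Gras} to power integral bases, and by Freitas, Kraus
and Siksek \cite{FKS} to the unit equation. We need a multiple of $q_F$ that is
linear in each conjugate.

Let $\alpha$, $\beta \in \OO_F$. For $J \subseteq \Z/\ell\Z$ define the rational
integer
\[
t_J=\Tr_{F/\Q}\Bigl(\prod_{j \in J}\sigma^j\alpha\prod_{j \notin J}\sigma^j\beta\Bigr).
\]

\begin{lemma}\label{lem:cong}
If $|J|=|J'|$ then $q_F \mid t_J-t_{J'}$.
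\end{lemma}
\begin{proof}
Let $p$ be ramified and let $\fp$ be a prime above it. The inertia group is
non-trivial, so it contains $\sigma$. Thus
$t_J \equiv \ell\,\alpha^{|J|}\beta^{\ell-|J|} \pmod{\fp}$, and this depends
only on $|J|$.
\end{proof}

\begin{lemma}\label{lem:nonzero}
Suppose $\alpha$, $\beta$ are linearly independent over $\Q$. Then there are
$J$, $J'$ with $2 \le |J|=|J'| \le \ell-2$ and $t_J \ne t_{J'}$.
\end{lemma}
\begin{proof}
Suppose not. Since $t_J$ is unchanged by translating $J$, it then depends only
on $|J|$ for all $J$. Let $v_i=(\sigma^i\alpha,\sigma^i\beta) \in F^2$. The
$t_J$ are the coordinates of the tensor
\[
\sum_{i \in \Z/\ell\Z} v_i\otimes v_{i+1}\otimes\dots\otimes v_{i+\ell-1},
\]
which is therefore symmetric. Number its factors $0,\dots,\ell-1$. Contracting
the first two with the determinant gives
\[
\sum_i \det(v_i,v_{i+1})\; v_{i+2}\otimes\dots\otimes v_{i+\ell-1}=0.
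\]
The number $\xi=\alpha/\beta$ is irrational and so has $\ell$ distinct
conjugates. Hence no two of the $v_i$ are proportional.

Let $I$ be any set of four indices. Match the $\ell-4$ indices $i \notin I$ with
the factors $j=4,\dots,\ell-1$, and apply to factor $j$ the linear form
$\det(v_{i+j},\cdot\,)$. This form kills the $i$-th term and no other. What is
left is a non-trivial linear relation between the four tensors
$v_{i+2}\otimes v_{i+3}$ with $i \in I$. As $I$ is arbitrary, the
$\ell\times 4$ matrix with rows $v_i\otimes v_{i+1}$ has rank at most $3$. Its
columns list the conjugates of $\alpha\,\sigma\alpha$, $\alpha\,\sigma\beta$,
$\beta\,\sigma\alpha$, $\beta\,\sigma\beta$, so these four numbers are linearly
dependent over $\Q$. Therefore
\[
\sigma\xi\cdot(c\xi+d)=a\xi+b
\]
with $a$, $b$, $c$, $d \in \Q$ not all zero. Since $\xi$ and $\sigma\xi$ are
irrational, we have $c\xi+d \ne 0$ and $ad-bc \ne 0$. So some element of
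$\PGL_2(\Q)$ permutes the $\ell$ conjugates of $\xi$ cyclically. It has order
$\ell$, which forces $\cos(2\pi/\ell) \in \Q$. This is false for $\ell \ge 5$.
\end{proof}

\begin{lemma}\label{lem:primebox}
Let $\cB$ be a box of size $V$ with smallest side $B_{\min}$. Suppose $\cB$
contains an irrational element of $\OO_F$. Then
\[
q_F \le \frac{2\ell V}{B_{\min}^2}, \qquad
\#(\OO_F \cap \cB) \ll \frac{V}{\sqrt{\Delta_F}}+\Bigl(\frac{V}{q_F}\Bigr)^{1-1/\ell}.
\]
\end{lemma}
\begin{proof}
First let $\alpha$ be the irrational element and let $\beta=1$. For
$|J| \le \ell-2$ we have $|t_J| \le \ell V/B_{\min}^2$. The first inequality now
follows from Lemmas~\ref{lem:cong} and~\ref{lem:nonzero}.

The hypothesis also gives $\lambda_1 \le \lambda_2 \le 1$. Choose independent
integers $\alpha \in \lambda_1\cB$ and $\beta \in \lambda_2\cB$. For $|J| \ge 2$
we have $|t_J| \le \ell\lambda_1^2\lambda_2^{\ell-2}V$, so the same lemmas yield
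$\lambda_1^2\lambda_2^{\ell-2} \gg q_F/V$. We now apply \eqref{eqn:mink}. If
$k=\ell$ the count is $\ll V/\sqrt{\Delta_F}$. If $k<\ell$ then
\[
\lambda_1\cdots\lambda_k \ge \lambda_1\lambda_2^{\ell-2}
=(\lambda_1^2\lambda_2^{\ell-2})^{1-1/\ell}\,(\lambda_2/\lambda_1)^{1-2/\ell}
\gg (q_F/V)^{1-1/\ell}. \qedhere
\]
\end{proof}

\section{Spaces Spanned by Products of Conjugates}

From here on $G$ is a group of order $n \ge 5$. For each $F \in \cF(G)$ we fix
an isomorphism $G \cong \Gal(F/\Q)$. Subspaces and dimensions are taken over
$\Q$, and $UU'$ denotes the span of all products of elements of $U$ and $U'$.
The theorem of Hou, Leung and Xiang \cite{HLX} says that non-zero subspaces $U$,
$U'$ of a number field $F$ satisfy
\[
\dim UU' \ge \dim U+\dim U'-\dim K,
\]
where $K=\{x \in F : xUU' \subseteq UU'\}$ is the \textbf{stabilizer} of $UU'$.
The stabilizer is a subfield.

\begin{lemma}\label{lem:kneser}
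Let $W \subseteq F$ be a subspace of dimension $w$ containing $1$ and a
generator of $F$. Let $t=\lfloor 2n/w\rfloor$. Then $W^t=F$.
\end{lemma}
\begin{proof}
Suppose $W^t \ne F$. Then the stabilizer $K$ of $W^t$ is a proper subfield. Put
$U=KW$, so that $U^t=W^t$. For $1 \le i \le t$, the stabilizer of $U^i$ contains
$K$ and stabilizes $U^t$, so it equals $K$. Also $U$ is a $K$-vector space
properly containing $K$, whence $\dim K \le \frac12\dim U$. Thus
$\dim U^i \ge \dim U^{i-1}+\frac12\dim U$ for $2 \le i \le t$. We obtain
$\dim U^t \ge (t+1)w/2>n$, which is absurd.
\end{proof}

The following is a form of Siegel's lemma; compare \cite{BV}.

\begin{lemma}\label{lem:siegel}
Let $u_1,\dots,u_m \in \OO_F$ span a subspace of dimension $\rho$, where
$1 \le \rho<m \le 2n$. Put
$N=\prod_{\tau \in G}\max(1,|\tau u_1|,\dots,|\tau u_m|)$. Then there is a
non-zero $a \in \Z^m$ with $\sum a_ju_j=0$ and
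$\max|a_j| \ll N^{\rho/(n(m-\rho))}$.
\end{lemma}
\begin{proof}
Let $\Lambda \subset \Z^m$ be the lattice of relations. It is primitive of rank
$m-\rho$, and its orthogonal complement in $\Z^m$ has the same determinant. Let
$e_1,\dots,e_\rho$ be a basis of this complement. Then
$u=(u_1,\dots,u_m)=\sum y_ie_i$, where the $y_i \in \OO_F$ are linearly
independent over $\Q$. Choose $\tau_1,\dots,\tau_\rho \in G$ with
$\delta=\det(\tau_ky_i) \ne 0$. For every $\tau \in G$,
\[
\tau\tau_1u\wedge\dots\wedge\tau\tau_\rho u=\tau(\delta)\; e_1\wedge\dots\wedge e_\rho.
\]
Take lengths, apply Hadamard's inequality and multiply over $\tau$. Since
$|\Norm\delta| \ge 1$, this gives $(\det\Lambda)^n \ll N^\rho$. Now apply
Minkowski's first theorem to $\Lambda$.
\end{proof}

We can now show that if \eqref{eqn:disc} fails, then a few conjugates of
$\theta$ determine the others through relations with very small coefficients.

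\begin{lemma}\label{lem:dichotomy}
Let $A \ge 1$. Let $\theta \in \OO_F$ generate $F \in \cF(G)$, and suppose
$\theta$ does not satisfy \eqref{eqn:disc}. Then there are
$\sigma_1,\dots,\sigma_s \in G$ with $1 \le s \le 3\log n$, and a set
$\mathcal{M}$ of fewer than $n/A$ squarefree monomials in $s$ variables, with
the following property. Write $\xi=(\sigma_1\theta,\dots,\sigma_s\theta)$. For
every $\sigma \in G$ there are integer linear combinations $a_\sigma$,
$b_\sigma$ of the monomials in $\mathcal{M}$, with coefficients
$\ll M(\theta)^{3(s+1)/n}$, such that
\[
b_\sigma(\xi) \ne 0, \qquad \sigma\theta=a_\sigma(\xi)/b_\sigma(\xi).
\]
\end{lemma}
\begin{proof}
Start with $W=\Q$. For as long as some $\sigma \in G$ satisfies
\[
\dim\bigl(W+(\sigma\theta)W\bigr) \ge \tfrac32\dim W,
\]
replace $W$ by $W+(\sigma\theta)W$. Let $\sigma_1,\dots,\sigma_s$ be the
elements used. Then $s \ge 1$ and $(3/2)^s \le n$, so $s \le 3\log n$. The final
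space $W$ is spanned by the squarefree monomials in $\xi$. Let $\mathcal{M}$ be
a set of monomials giving a basis, and let $w=\dim W$.

Suppose $w \ge n/A$. By Lemma~\ref{lem:kneser} we have $W^t=F$ for some
$t \le 2A$. So $F$ has a basis $u_1,\dots,u_n$ of monomials in $\xi$ having
degree at most $t$ in each variable. These are integers, and therefore
\[
\sqrt{|\Delta_F|} \le |\det(\tau u_j)| \le
n!\prod_{\tau \in G}\prod_{i=1}^s\max(1,|\tau\sigma_i\theta|)^t=n!\,M(\theta)^{st}.
\]
This gives \eqref{eqn:disc}, contrary to assumption. Hence $w<n/A$.

Let $\sigma \in G$. As the process has stopped, the $2w$ integers $\mu(\xi)$ and
$(\sigma\theta)\mu(\xi)$, for $\mu \in \mathcal{M}$, span a space of dimension
$\rho<3w/2$. Apply Lemma~\ref{lem:siegel} to them. Here $\rho/(2w-\rho)<3$ and
$N \le M(\theta)^{s+1}$. We obtain a non-trivial relation
$(\sigma\theta)\,b_\sigma(\xi)=a_\sigma(\xi)$ with coefficients of the required
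size. If $b_\sigma(\xi)=0$ then also $a_\sigma(\xi)=0$, and the relation would
be trivial because the $\mu(\xi)$ are linearly independent.
\end{proof}

\section{Galois Orbits on Subvarieties}

In this section $n>120$. Let $\cP=(\PP^1)^G$, with coordinates $x_\tau$ for
$\tau \in G$. Each $g \in G$ acts on $\cP$ by $(gx)_\tau=x_{g\tau}$. Let
$\cL_\tau$ be the pull-back of $\OO(1)$ from the factor $\tau$, and let
$\cL=\sum_\tau\cL_\tau$. The \textbf{degree} of a closed subset of $\cP$ is the
sum of the $\cL$-degrees of its geometrically irreducible components.

To $\theta \in \Theta(X)$ we attach the point $x(\theta)=(\tau\theta)_{\tau \in G}$.
Its coordinates are distinct, and \emph{its Galois orbit is equal to its
$G$-orbit}.

Let $\Phi(x)=\sum_{J \subseteq G}y_J\prod_{\tau \in J}x_\tau$, homogenized in
each $x_\tau$, where the $y_J$ are indeterminates. This is a non-zero linear form
in the $y_J$, and up to scaling it determines the point $x$. The coefficients of
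$\prod_{g \in G}\Phi(gx)$, as a form in the $y_J$, therefore define a finite
morphism $\pi:\cP \to \PP^N$ over $\Q$ whose fibres are the $G$-orbits. Here $N$
depends only on $n$, and $\pi^*\OO(1)=n\cL$. The coefficients of
$\Phi(gx(\theta))$ are algebraic integers of absolute value at most $M(\theta)$.
Hence
\begin{equation}\label{eqn:height}
\pi(x(\theta)) \text{ is a rational point of height } \ll M(\theta)^n.
\end{equation}

\begin{lemma}\label{lem:degree}
Let $Y \subseteq \cP$ be closed, $G$-stable, defined and irreducible over $\Q$,
and of dimension $j \ge 1$. Suppose $Y$ contains a point $x(\theta)$. Then
$\cL^j\cdot Y \ge (n/e)^j$. If $j=1$ then $\cL\cdot Y \ge 3n$.
\end{lemma}
\begin{proof}
The $x_\tau$ are distinct elements of the function field $\Q(Y)$, and they
generate it. So $G$ acts faithfully on $\Q(Y)$, permuting the $x_\tau$ simply
transitively.

Let $B \subseteq G$ index a transcendence basis, so $|B|=j$. Let
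$C \subseteq G$ index a set of coordinates of transcendence degree $i$. Every
translate $gB$ indexes algebraically independent elements, so
$|gB \cap C| \le i$. Averaging over $g$ gives $|C| \le in/j$. In particular, at
most $in/j$ coordinates are algebraic over $i$ given ones. The number of ordered
algebraically independent $j$-tuples of coordinates is thus at least
\[
\prod_{i=0}^{j-1}\Bigl(n-\frac{in}{j}\Bigr)=\frac{n^j\,j!}{j^j} \ge \Bigl(\frac{n}{e}\Bigr)^j.
\]
Now $\cL^j\cdot Y$ is the sum of the non-negative integers
$\cL_{\tau_1}\cdots\cL_{\tau_j}\cdot Y$. Such a term is positive when
$x_{\tau_1},\dots,x_{\tau_j}$ are algebraically independent. This proves the
first assertion.

Let $j=1$. Then $\cL\cdot Y=nd$, where $d=[\Q(Y):\Q(x_\tau)]$ is independent of
$\tau$. We suppose $d \le 2$ and show that $n \le 120$. Note first that if
$[k:\Q] \le 2$, then a finite subgroup of $\PGL_2(k)$ has order at most $60$.
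Indeed, it is cyclic, dihedral, $A_4$, $S_4$ or $A_5$. Moreover an element of
order $m$ forces $\cos(2\pi/m) \in k$, and so $m \le 12$.

Let $k$ be the field of constants of $\Q(Y)$. If $k \ne \Q$, then $k$ is
quadratic and $\Q(Y)=k(x_\tau)$. A subgroup of index at most $2$ in $G$ embeds
in $\PGL_2(k)$, so $n \le 120$. If $k=\Q$, then $G$ acts faithfully over $\Q$ on
the smooth projective model of $Y$, and there are three cases.
\begin{itemize}
\item In genus $0$ the curve becomes $\PP^1$ over a field of degree at most $2$,
so $n \le 60$.
\item In genus $1$ a subgroup of index at most $6$ acts through translations by
rational torsion points of the Jacobian. By Mazur's theorem \cite{Mazur} there
are at most $16$ such points, so $n \le 96$.
\item In genus at least $2$ the curve is hyperelliptic. Its hyperelliptic
subfield $\Q(x_\tau)$ is preserved by $G$, which acts on it with kernel of order
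at most $2$. So $n \le 120$.
\end{itemize}
Since $n>120$, we conclude that $d \ge 3$.
\end{proof}

We use the following theorem of Broberg \cite{Broberg}; see also
\cite[Theorem 1.2]{Marmon}. Let $T \subseteq \PP^N$ be a geometrically
irreducible variety over $\Q$, of dimension $j \ge 1$ and degree $d$. Then the
rational points of $T$ of height at most $B$ lie on
\[
O_{N,d,\varepsilon}\bigl(B^{(j+1)/d^{1/j}+\varepsilon}\bigr)
\]
hypersurfaces over $\Q$ of degree $O_{N,d,\varepsilon}(1)$, none of which
contains $T$. We apply it by induction on the dimension, as is done in
\cite{ELV}. It is essential that the constants do not depend on the equations
of $T$.

\begin{lemma}\label{lem:count}
Let $s \ge 1$. Let $Y \subseteq \cP$ be a closed subset defined over $\Q$, of
dimension at most $s$ and degree at most $\delta$. Then
\[
\#\{\theta \in \Theta(X) : x(\theta) \in Y\} \ll_{n,\delta,\varepsilon}
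X^{2/3+5s^2/\sqrt{n}+\varepsilon}.
\]
\end{lemma}
\begin{proof}
Put $\nu_1=2/3$ and $\nu_j=5j/\sqrt{n}$ for $j \ge 2$. We prove by induction on
$j=\dim Y$ that the count is
$\ll_{n,\delta,\varepsilon} X^{\nu_1+\dots+\nu_j+\varepsilon}$. For $j=0$ it is
at most $\delta$. Let $j \ge 1$. We may assume that $Y$ is irreducible over $\Q$
and contains some $x(\theta)$. Let $Y_1,\dots,Y_m$ be its geometric components,
and put
\[
Y^*=\bigcap_{g \in G}gY \;\cap\; \bigcap_{i=1}^m\Bigl(\bigcup_{g \in G}gY_i\Bigr).
\]
This is a closed subset of $Y$ defined over $\Q$, and by B\'ezout's theorem its
degree is bounded in terms of $n$ and $\delta$. If $x(\theta) \in Y$, then its
Galois orbit lies in $Y$ and meets every $Y_i$. This orbit is also its
$G$-orbit, so $x(\theta) \in Y^*$. If $Y^* \ne Y$ then $\dim Y^*<j$, and the
induction hypothesis applies.

Suppose $Y^*=Y$. Then $Y$ is $G$-stable and $G$ permutes the $Y_i$ transitively.
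Hence $T=\pi(Y)$ is geometrically irreducible of dimension $j$. The points of
$Y$ with distinct coordinates form a dense open subset, so $Y \to T$ has degree
$n$. By the projection formula,
\[
\deg T=n^{j-1}\,(\cL^j\cdot Y).
\]
We apply Broberg's theorem to $T$, taking $B \ll X^n$ by \eqref{eqn:height}. Up
to $\varepsilon$, the exponent of $X$ in the number of hypersurfaces is
$n(j+1)/(\deg T)^{1/j}$. By Lemma~\ref{lem:degree}, this is at most $2/3$ if
$j=1$, and at most
\[
e\,(j+1)\,n^{1/j-1} \le 5j/\sqrt{n}
\]
if $j \ge 2$. The inverse image of each hypersurface meets $Y$ in a closed set
defined over $\Q$, of dimension less than $j$ and degree
$O_{n,\delta,\varepsilon}(1)$. Applying the induction hypothesis to these sets
completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:disc}}

For (i), apply Lemma~\ref{lem:primebox} to the box with sides
$B_v=\max(1,|\theta_v|)$, whose size is $M(\theta)$. We get
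$q_F \le 2\ell M(\theta)$, and (i) follows from \eqref{eqn:cond}.

We turn to (ii). Fix a generating set $\Gamma$ of $G$ with
$|\Gamma| \le \log_2 n \le 2\log n$. Let $\theta \in \Theta(X)$ violate
\eqref{eqn:disc}. Lemma~\ref{lem:dichotomy} provides elements
$\sigma_1,\dots,\sigma_s$, a set $\mathcal{M}$, and polynomials $a_\sigma$,
$b_\sigma$. We keep these polynomials only for $\sigma=\gamma\sigma_i$, where
$\gamma \in \Gamma$ and $1 \le i \le s$. We call the resulting collection the
\textbf{type} of $\theta$.

There are $O(1)$ choices for the $\sigma_i$ and $\mathcal{M}$. A type contains
at most $6(\log n)^2$ pairs $(a_\sigma,b_\sigma)$. Each pair has at most $2n/A$
coefficients, and each coefficient is $\ll X^{12(\log n)/n}$, because
$s+1 \le 4\log n$. Hence the number of types is
\begin{equation}\label{eqn:types}
\ll X^{144(\log n)^3/A}.
\end{equation}

Fix a type. For a point $x$ of the affine space
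$\mathbb{A}^G \subset \cP$ and for $\tau \in G$, write
$x^{(\tau)}=(x_{\tau\sigma_1},\dots,x_{\tau\sigma_s})$. Let $Z$ be the locally
closed subset of $\mathbb{A}^G$ defined by
\[
b_{\gamma\sigma_i}(x^{(\tau)}) \ne 0, \qquad
x_{\tau\gamma\sigma_i}\,b_{\gamma\sigma_i}(x^{(\tau)})=a_{\gamma\sigma_i}(x^{(\tau)})
\qquad (\tau \in G,\ \gamma \in \Gamma,\ 1 \le i \le s).
\]
If $\theta$ has this type then $x(\theta) \in Z$, as we see by applying $\tau$
to the relations of Lemma~\ref{lem:dichotomy}.

We \textbf{claim} that $\dim Z \le s$. For $x \in Z$, the equations express
$x^{(\tau\gamma)}$ in terms of $x^{(\tau)}$. Every element of $G$ is a product
of elements of $\Gamma$. So $x^{(1)}$ determines every $x^{(\tau)}$, and hence
determines $x$. Thus $Z$ projects injectively to $\mathbb{A}^s$, which proves
the claim.

The set $Z$ is open in an affine algebraic set defined by equations of degree at
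most $s+1$. By B\'ezout's theorem its closure in $\cP$ has degree $O(1)$. This
closure is defined over $\Q$. By Lemma~\ref{lem:count}, the number of
$\theta \in \Theta(X)$ of the given type is
$\ll_{n,\varepsilon} X^{2/3+45(\log n)^2/\sqrt{n}+\varepsilon}$, uniformly in
the type. Multiplying by \eqref{eqn:types} gives (ii).

\section{Proof of Theorem~\ref{thm:main}}

We have $E(G,H)=\sum_{F \in \cF(G)}E_F(H)$. All sums below are over $\cF(G)$.
We shall show that $\sum|\Delta_F|^{-1/2}$ converges and that, for each
$D \ge 1$,
\begin{equation}\label{eqn:tail}
\limsup_{H \to \infty}\;\frac{1}{H(\log H)^{r-1}}\sum_{|\Delta_F|>D}E_F(H)
\;\ll\; \sum_{|\Delta_F|>D}|\Delta_F|^{-1/2}.
\end{equation}
The theorem follows on applying Lemma~\ref{lem:fixed} to the finitely many
fields with $|\Delta_F| \le D$, and then letting $D \to \infty$. Put
$X=\sqrt{n+1}\,H$, so that every polynomial counted has its roots in
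$\Theta(X)$.

Suppose first that $n \ge 10^{40}$. Lemke Oliver \cite[Theorem 1.4]{LO} has
shown that for every group $G$ of order $n$ and all $Y \ge 1$,
\begin{equation}\label{eqn:LO}
\#\{F \in \cF(G) : |\Delta_F| \le Y\} \ll Y^{4/\sqrt{n}}.
\end{equation}
In particular $\sum|\Delta_F|^{-1/2}$ converges. Apply part (ii) of
Theorem~\ref{thm:disc} with $A=n^{1/4}$, for which $\eta<1/50$. Apart from
$O(X^{3/4})$ exceptions, the elements of $\Theta(X)$ generate fields with
$|\Delta_F| \ll X^{12n^{1/4}\log n}$. By \eqref{eqn:LO}, the number of these
fields is
\[
\ll X^{48(\log n)/n^{1/4}} \le X^{1/4}.
\]
Summing \eqref{eqn:uniform} over them, we find
\[
\sum_{|\Delta_F|>D}E_F(H) \ll
X(\log X)^{r-1}\sum_{|\Delta_F|>D}|\Delta_F|^{-1/2}+X^{3/4}(\log X)^{r-1},
\]
which gives \eqref{eqn:tail}.

Now suppose that $n=\ell \ge 5$ is prime, so $r=\ell$. There are
$O(Y^{1/(\ell-1)})$ cyclic fields of degree $\ell$ with discriminant at most $Y$
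\cite{Wright}. Hence $\sum\Delta_F^{-1/2}$ converges and, by \eqref{eqn:cond},
there are $O(Q)$ fields with $q_F \le Q$. Order the real places of each field in
any way, so that the same dyadic boxes serve for all fields. Fix a dyadic box of
size $V \le 2^\ell X$. By Lemma~\ref{lem:primebox}, the total number of
irrational integers it contains, over all fields with $\Delta_F>D$, is
\[
\ll V\sum_{\Delta_F>D}\Delta_F^{-1/2}
+\sum_{q_F \le 2\ell V/B_{\min}^2}\Bigl(\frac{V}{q_F}\Bigr)^{1-1/\ell}
\ll V\sum_{\Delta_F>D}\Delta_F^{-1/2}+V B_{\min}^{-2/\ell}.
\]
We sum over the boxes using \eqref{eqn:dyadic} and the sentence following it.
The first term contributes
$\ll X(\log X)^{\ell-1}\sum_{\Delta_F>D}\Delta_F^{-1/2}$. Grouping the boxes by
the value $B_{\min}=2^b$, the second contributes
\[
\ll X(\log X)^{\ell-2}\sum_{b \ge 0}2^{-2b/\ell} \ll X(\log X)^{\ell-2}.
\]
So \eqref{eqn:tail} holds in this case also.

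\section{Proof of Corollary~\ref{cor}}

We sum the formula of Theorem~\ref{thm:main} over the finitely many groups of
order $n$. A group for which $\cF(G)$ has no totally real member contributes
$O(H(\log H)^{n/2-1})$. For a totally real field we have $r_F=n$ and
$\kappa_F=2^n\Delta_F^{-1/2}$, and this gives the stated value of $c_n$. It is
positive, because $\Q(\zeta_p)^+$ has a subfield of degree $n$ for every prime
$p \equiv 1 \pmod{2n}$.

Finally let $n=\ell$. A cyclic field of degree $\ell$ and conductor $m$ has
discriminant $m^{\ell-1}$, and corresponds to $\ell-1$ primitive Dirichlet
characters of order $\ell$ and conductor $m$. Such a character is uniquely a
non-empty product of characters of order $\ell$ whose conductors are distinct,
and are either $\ell^2$ or primes $p \equiv 1 \pmod{\ell}$. Each of these
conductors carries $\ell-1$ primitive characters of order $\ell$. Summing
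$m^{-(\ell-1)/2}$ over all the characters and dividing by $\ell-1$ yields the
Euler product for $c_\ell$.

\begin{thebibliography}{99}

\bibitem{Barroero} F.~Barroero, \emph{Counting algebraic integers of fixed degree and bounded height}, Monatsh. Math. \textbf{175} (2014), 25--41.

\bibitem{BP1} O.~Ben-Porath, \emph{Counting polynomials via Galois actions on root subsets}, arXiv:2603.14617.

\bibitem{BP2} O.~Ben-Porath, \emph{Enumerative Galois theory via uniform Bombieri--Lang}, arXiv:2612.46628.

\bibitem{Bhargava} M.~Bhargava, \emph{Galois groups of random integer polynomials and van der Waerden's Conjecture}, Ann. of Math. \textbf{201} (2025), 339--377.

\bibitem{BV} E.~Bombieri and J.~Vaaler, \emph{On Siegel's lemma}, Invent. Math. \textbf{73} (1983), 11--32.

\bibitem{Broberg} N.~Broberg, \emph{A note on a paper by R. Heath-Brown: ``The density of rational points on curves and surfaces''}, J. Reine Angew. Math. \textbf{571} (2004), 159--178.

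\bibitem{Cassels} J.~W.~S.~Cassels, \emph{An Introduction to the Geometry of Numbers}, Springer, 1959.

\bibitem{CD} S.~Chow and R.~Dietmann, \emph{Enumerative Galois theory for cubics and quartics}, Adv. Math. \textbf{372} (2020), 107282.

\bibitem{ELV} J.~S.~Ellenberg, B.~Lawrence and A.~Venkatesh, \emph{Sparsity of integral points on moduli spaces of varieties}, arXiv:2109.01043.

\bibitem{FKS} N.~Freitas, A.~Kraus and S.~Siksek, \emph{The unit equation over cyclic number fields of prime degree}, Algebra Number Theory \textbf{15} (2021), 2647--2653.

\bibitem{Gras} M.-N.~Gras, \emph{Non monog\'en\'eit\'e de l'anneau des entiers des extensions cycliques de $\Q$ de degr\'e premier $\ell \ge 5$}, J. Number Theory \textbf{23} (1986), 347--353.

\bibitem{Henk} M.~Henk, \emph{Successive minima and lattice points}, Rend. Circ. Mat. Palermo (2) Suppl. \textbf{70} (2002), 377--384.

\bibitem{HLX} X.-D.~Hou, K.~H.~Leung and Q.~Xiang, \emph{A generalization of an addition theorem of Kneser}, J. Number Theory \textbf{97} (2002), 1--9.

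\bibitem{LO} R.~J.~Lemke Oliver, \emph{Enumerating Galois extensions of number fields}, arXiv:2406.04033.

\bibitem{LOT} R.~J.~Lemke Oliver and F.~Thorne, \emph{Upper bounds on polynomials with small Galois group}, Mathematika \textbf{66} (2020), 1054--1059.

\bibitem{Mahler} K.~Mahler, \emph{An inequality for the discriminant of a polynomial}, Michigan Math. J. \textbf{11} (1964), 257--262.

\bibitem{Marmon} O.~Marmon, \emph{A generalization of the Bombieri--Pila determinant method}, arXiv:0905.4443.

\bibitem{Mazur} B.~Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES \textbf{47} (1977), 33--186.

\bibitem{vdW} B.~L.~van der Waerden, \emph{Die Seltenheit der reduziblen Gleichungen und der Gleichungen mit Affekt}, Monatsh. Math. Phys. \textbf{43} (1936), 133--147.

\bibitem{Widmer} M.~Widmer, \emph{Integral points of fixed degree and bounded height}, Int. Math. Res. Not. (2016), 3906--3943.

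\bibitem{Wright} D.~J.~Wright, \emph{Distribution of discriminants of abelian extensions}, Proc. London Math. Soc. (3) \textbf{58} (1989), 17--50.

\bibitem{Xiao} S.~Y.~Xiao, \emph{On monic abelian cubics}, arXiv:1906.08625.

\end{thebibliography}

\end{document}
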